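\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\sgn}{sgn}

\title{A short proof that bounded independence fools\\ Gaussian polynomial threshold functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kane proved that $k$-independent Gaussians fool degree-$d$ polynomial threshold functions with error $O(\epsilon)$, for some $k=O_d(\epsilon^{-2^{O(d)}})$. We give a proof of under two pages, with $k=O((d/\epsilon)^{4d+4})$. It uses no decomposition of the polynomial. It rests on the observation that the truncated noise operator almost commutes with multiplication by a low-degree polynomial. In a separate section we use the same operator to improve the bound to $k=O(d^5\epsilon^{-2}\log^5(2d/\epsilon))$.
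\end{abstract}

\section{Introduction}

Throughout, $Y$ is a standard Gaussian vector in $\R^n$. A random vector $X$ in $\R^n$ is a \emph{$k$-independent family of Gaussians} if any $k$ or fewer of its coordinates are independent standard Gaussians. We say that $X$ \emph{matches $k$ moments} if $\E f(X)=\E f(Y)$ for every polynomial $f$ of degree at most $k$. A $k$-independent family of Gaussians matches $k$ moments, because a monomial of degree at most $k$ involves at most $k$ coordinates.

Constants in $O(\cdot)$ are absolute unless a subscript is shown. Logarithms are natural, and $\sgn(0)$ may be any fixed number in $[-1,1]$.

\begin{theorem}\label{thm:main}
Let $d\ge1$ be an integer and let $0<\epsilon<1$. There is $k=O((d/\epsilon)^{4d+4})$ such that, for every $n$, every real polynomial $p$ on $\R^n$ of degree at most $d$, and every $X$ that matches $k$ moments,
\[
|\E\sgn p(X)-\E\sgn p(Y)|=O(\epsilon).
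\]
\end{theorem}

This contains the main theorem of Kane \cite{Kane}, which gives the same conclusion for $k$-independent Gaussians with $k=O_d(\epsilon^{-2^{O(d)}})$.

\paragraph{Previous work.}
Diakonikolas, Gopalan, Jaiswal, Servedio and Viola \cite{DGJSV} showed that bounded independence fools halfspaces. Diakonikolas, Kane and Nelson \cite{DKN} treated degree $2$. In the Gaussian case their bounds are $O(\epsilon^{-2})$ for $d=1$ and $O(\epsilon^{-8})$ for $d=2$. Klivans and Meka \cite{KlM} gave another proof for degree $2$, with a weaker bound.

For general $d$, the only earlier proof we know is Kane's, which gives $k=O_d(\epsilon^{-4d\cdot7^d})$. It combines Lata\l a's moment estimates for Gaussian chaoses, decoupling, a recursive structure theorem for multilinear polynomials, mollification and Taylor expansion at $d$ different scales, and a reduction to the multilinear case. Slot, Tiegel and Wiedmer \cite{STW} adapted that proof to approximate moment matching. Klivans, Stavropoulos and Vasilyan \cite{KSV} recently gave a simpler argument for polynomials that depend on few directions, but their bound grows with the number of directions. There are also pseudorandom generators of seed length $\mathrm{poly}(d/\epsilon)\log n$ \cite{OST,KM}. These use particular distributions and do not cover an arbitrary $k$-independent family.

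\paragraph{What is new.}
The main contribution is the proof of Theorem~\ref{thm:main} in Section~\ref{sec:proof}. It uses none of the ingredients of Kane's proof listed above, and it has no induction. Beyond textbook Gaussian and Fourier analysis, it needs only the Carbery--Wright inequality, which Kane also uses.

The idea is as follows. Let $q_s$ be a damped and truncated Hermite expansion of $e^{isp}$. We would like $q_s-e^{isp}$ to be small at $X$. This error is not a polynomial, so moment matching does not control it directly. However, $e^{isp}$ solves the equation $\partial_s q=ipq$, and the \emph{residual} $\partial_s q_s-ipq_s$ is a low-degree polynomial. The residual therefore has the same mean square at $X$ as at $Y$, where it is easy to bound. Since $p$ is real, a small residual forces a small error.

The same principle, applied to $1/(p-iy)$ in place of $e^{isp}$, gives a stronger bound with a little more work.

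\begin{theorem}\label{thm:poly}
Theorem~\ref{thm:main} holds with $k=O(d^5\epsilon^{-2}\log^5(2d/\epsilon))$.
\end{theorem}

To our knowledge this is the first dimension-free bound that is polynomial in $d$ and $1/\epsilon$. Kane \cite{Kane} conjectured that $k=O(d^2\epsilon^{-2})$ suffices. Theorem~\ref{thm:poly} has the conjectured dependence on $\epsilon$ up to logarithms, but not the conjectured dependence on $d$. It is proved in Section~\ref{sec:poly}, which is not needed for Kane's theorem.

\section{Standard facts}

Functions may be complex valued. We write $\|f\|_r=(\E|f(Y)|^r)^{1/r}$ and $\|f\|=\|f\|_2$. The following facts concern only the true Gaussian $Y$. For the first two, see \cite{Janson} or \cite[Chapters 9 and 11]{OD}.

\paragraph{Hermite expansion and noise.}
Every $f$ with $\|f\|<\infty$ is an orthogonal sum $\sum_{j\ge0}f_j$. Here $f_j=\sum_H\E[f(Y)H(Y)]\,H$, where $H$ runs over the finitely many orthonormal Hermite polynomials of degree $j$. In particular $f_0=\E f(Y)$, and if $f$ is a polynomial then $f_j=0$ for $j>\deg f$.

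For $0<\rho<1$, let $Y'=\rho Y+\sqrt{1-\rho^2}\,Z$, where $Z$ is an independent copy of $Y$. The pairs $(Y,Y')$ and $(Y',Y)$ have the same law. The noise operator is
\[
Uf(x)=\E f\big(\rho x+\sqrt{1-\rho^2}\,Z\big)=\E[f(Y')\mid Y=x],
\qquad\text{and}\qquad Uf=\sum_{j\ge0}\rho^jf_j .
\]

\paragraph{Hypercontractivity.}
If $f$ is a real polynomial of degree at most $j$ and $r\ge2$, then $\|f\|_r\le(r-1)^{j/2}\|f\|$.

\paragraph{Anticoncentration (Carbery and Wright \cite[Theorem 8]{CW}).}
If $p$ is a real polynomial of degree at most $d$ and $\|p\|=1$, then $\Pr(|p(Y)|\le\delta)=O(d\,\delta^{1/d})$ for all $\delta>0$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

The case $p=0$ is trivial, so we scale $p$ to have $\|p\|=1$. Let $m\ge3$ be an integer, to be chosen at the end, and suppose that $X$ matches $k=2(m+d)$ moments. Put
\[
t=\frac{5d\log m}{m},\qquad \rho=e^{-t},\qquad Tf=\sum_{j\le m}\rho^jf_j .
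\]
Then $Tf$ is a polynomial of degree at most $m$ with the same Gaussian mean as $f$, and $T1=1$.

\subsection*{Step 1: Truncation is negligible}

We claim that whenever $\|h\|<\infty$,
\begin{equation}\label{eq:tail}
\|(U-T)h\|\le m^{-3d}\|h\|
\qquad\text{and}\qquad
\|p\cdot(U-T)h\|\le m^{-3d}\|h\|.
\end{equation}
Since $(\log j)/j$ decreases for $j\ge3$, we have $\rho^j\le j^{-5d}$ for all $j\ge m$. This gives the first bound. For $j\ge3$ and real $h$, H\"older's inequality and hypercontractivity give
\[
\|p\,h_j\|\le\|p\|_{2j+2}\,\|h_j\|_{2+2/j}
\le(2j+1)^{d/2}(1+2/j)^{j/2}\|h_j\|\le e\,j^d\|h\|.
\]
The resulting bound also holds for complex $h$: square it and add the real and imaginary parts. Hence
\[
\|p\cdot(U-T)h\|\le\sum_{j>m}\rho^j\|p\,h_j\|
\le e\|h\|\sum_{j>m}j^{-4d}
\le\frac{e\,m^{1-4d}}{4d-1}\|h\|\le m^{-3d}\|h\|.
\]

\subsection*{Step 2: $T$ almost commutes with $p$}

We claim that if $|h|\le1$ everywhere, then
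\begin{equation}\label{eq:comm}
\|T(ph)-p\,Th\|\le\beta:=4d\sqrt{\frac{\log m}{m}}.
\end{equation}
For the untruncated operator we have
\[
\big(U(ph)-p\,Uh\big)(Y)=\E\big[(p(Y')-p(Y))\,h(Y')\mid Y\big].
\]
By Jensen's inequality,
\[
\|U(ph)-p\,Uh\|^2\le\E\big(p(Y')-p(Y)\big)^2
=2\sum_{j\le d}(1-\rho^j)\|p_j\|^2\le2dt .
\]
Since $\|ph\|\le1$ and $\|h\|\le1$, Step 1 shows that replacing $U$ by $T$ changes the norm by at most $2m^{-3d}$. Finally, $\sqrt{2dt}+2m^{-3d}\le\beta$.

\subsection*{Step 3: The characteristic functions are close}

We claim that for every real $s$,
\begin{equation}\label{eq:char}
\big|\E e^{isp(X)}-\E e^{isp(Y)}\big|\le\beta|s|.
\end{equation}
By conjugation we may assume $s\ge0$. Define the polynomials
\[
q_s=T(e^{isp}),\qquad r_s=T(p\,e^{isp})-p\,T(e^{isp}),
\]
of degrees at most $m$ and $m+d$. Both $q_s$ and $|r_s|^2$ are polynomials of degree at most $k$. So moment matching and \eqref{eq:comm} give
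\begin{equation}\label{eq:transfer}
\E q_s(X)=\E q_s(Y)=\E e^{isp(Y)},
\qquad
\E|r_s(X)|^2=\|r_s\|^2\le\beta^2 .
\end{equation}

The finitely many Hermite coefficients of $q_s$ may be differentiated in $s$ under the expectation. Thus $\partial_sq_s=iT(p\,e^{isp})=ip\,q_s+ir_s$, or equivalently
\[
\partial_s\big(e^{-isp}q_s\big)=i\,e^{-isp}\,r_s .
\]
Since $q_0=1$ and $p$ is real, integrating gives
\[
\big|q_s(x)-e^{isp(x)}\big|\le\int_0^s|r_u(x)|\,du
\qquad\text{for every }x\in\R^n .
\]
Put $x=X$ and take expectations. By \eqref{eq:transfer} and Cauchy--Schwarz, this proves \eqref{eq:char}.

\subsection*{Step 4: From characteristic functions to signs}

This is the usual smoothing argument. Fix $\delta>0$, and let $\varphi$ be the distribution function of the triangular density $\delta^{-1}(1-|v|/\delta)_+$. It rises from $0$ to $1$ on $[-\delta,\delta]$. By Fourier inversion,
\[
\varphi'(v)=\int_\R w(s)e^{isv}\,ds,
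\qquad w(s)=\frac{1-\cos\delta s}{\pi\delta^2s^2}\ge0,
\qquad \int_\R w(s)\,ds=\varphi'(0)=\frac1\delta .
\]
So for every real $a$,
\[
\varphi(v+a)=\varphi(a)+\int_\R w(s)\,e^{isa}\,\frac{e^{isv}-1}{is}\,ds .
\]
The integrand has modulus at most $w(s)|v|$, so Fubini's theorem applies. Then \eqref{eq:char} gives
\[
|\E\varphi(p(X)+a)-\E\varphi(p(Y)+a)|\le\beta/\delta .
\]
Now $2\varphi(v-\delta)-1\le\sgn v\le2\varphi(v+\delta)-1$. These two bounds differ by at most $2$, and they agree when $|v|\ge2\delta$. Taking $a=\pm\delta$, we conclude that
\[
|\E\sgn p(X)-\E\sgn p(Y)|\le\frac{2\beta}{\delta}+2\Pr\big(|p(Y)|\le2\delta\big).
\]

Take $\delta=\frac12(\epsilon/d)^d$ and $m=\lceil8^4(d/\epsilon)^{4d+4}\rceil$. The second term is $O(\epsilon)$ by anticoncentration. Since $\log m\le\sqrt m$, we have $\beta\le4d\,m^{-1/4}\le\epsilon\delta$, so the first term is at most $2\epsilon$. As $k=2(m+d)=O((d/\epsilon)^{4d+4})$, this proves Theorem~\ref{thm:main}, and with it Kane's theorem. \qed

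\section{A refinement: proof of Theorem~\ref{thm:poly}}\label{sec:poly}

The exponential dependence on $d$ above comes from comparing the fluctuation $p(Y')-p(Y)$ with the fixed small scale $\delta$. We now compare it with the local size of $p$.

Keep $p,m,X,t,\rho,U,T$ as at the start of Section~\ref{sec:proof}. We will show that for every $m\ge3$,
\begin{equation}\label{eq:rate}
|\E\sgn p(X)-\E\sgn p(Y)|=O\left(\frac{(d\log m)^{5/2}}{\sqrt m}\right).
\end{equation}
Theorem~\ref{thm:poly} follows by taking $m=3+\lceil d^5\epsilon^{-2}\log^5(2d/\epsilon)\rceil$. We may assume $t\le1/4$, since otherwise \eqref{eq:rate} is trivial.

Below, $|F|$ is the Euclidean norm of a vector, and $|\nabla F|$ is the Frobenius norm of the Jacobian matrix.

\begin{lemma}\label{lem:grad}
Let $F:\R^n\to\R^N$ be a nonzero polynomial map of degree at most $d$, and let $0<\theta\le1$. Then
\[
\E\min\left(1,\theta\frac{|\nabla F(Y)|}{|F(Y)|}\right)=O\big(d\,\theta\log(e/\theta)\big).
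\]
\end{lemma}

\begin{proof}
Let $\xi\in\R^N$ and $Y,Z\in\R^n$ be independent standard Gaussian vectors, and put
\[
g(\psi)=\langle\xi,F(Y\cos\psi+Z\sin\psi)\rangle .
\]
Almost surely $g(\psi)=e^{-id\psi}G(e^{i\psi})$ for a nonzero polynomial $G$ of degree at most $2d$. If $z_\ell$ are the roots of $G$, listed with multiplicity, then
\[
|g'(\psi)/g(\psi)|\le d+\sum_\ell|e^{i\psi}-z_\ell|^{-1}.
\]
For any complex $z$ we have $|e^{i\psi}-z|\ge|\psi-\arg z|/\pi$ whenever $|\psi-\arg z|\le\pi$ (take $\arg0=0$). The function $\min(1,\cdot)$ is subadditive on $[0,\infty)$. So the average of $\min(1,\theta|g'/g|)$ over a period is at most
\[
d\theta+2d\int_0^1\min(1,\theta/v)\,dv\le3d\,\theta\log(e/\theta).
\]
By rotation invariance of $(Y,Z)$, the law of $(g(\psi),g'(\psi))$ does not depend on $\psi$. Hence
\begin{equation}\label{eq:circle}
\E\min\big(1,\theta|g'(0)/g(0)|\big)\le3d\,\theta\log(e/\theta).
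\end{equation}

Now condition on $Y$ and write $A=\nabla F(Y)$. The variable $g'(0)=\langle\xi,AZ\rangle$ has second moment $|A|^2$ and fourth moment $3\E|AZ|^4\le9|A|^4$. By the Paley--Zygmund inequality, $|g'(0)|\ge|A|/2$ with probability at least $1/16$. By Chebyshev's inequality, $|g(0)|>6|F(Y)|$ with probability at most $1/36$. So, with conditional probability at least $1/30$,
\[
|g'(0)/g(0)|\ge\frac{|\nabla F(Y)|}{12\,|F(Y)|}.
\]
The expectation in the lemma is therefore at most $360$ times the one in \eqref{eq:circle}.
\end{proof}

\begin{lemma}\label{lem:inverse}
There is $\alpha=O((d\log m)^{3/2}/\sqrt m)$ such that, for every $y\ge m^{-2d}$, some complex polynomial $q$ of degree at most $m$ satisfies $\|1-(p-iy)q\|^2\le\alpha$.
\end{lemma}

\begin{proof}
Put $P=p-iy$, $h=\overline{UP}/U(|P|^2)$ and $q=Th$. Since $U(|P|^2)$ is at least $|UP|^2$ and at least $y^2$, we have $|h|\le1/y$. So \eqref{eq:tail} gives
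\[
\|P\cdot(U-T)h\|\le(1+y)\,m^{-3d}/y\le2/m .
\]
It remains to bound $\|1-P\,Uh\|^2$. By Jensen's inequality, the symmetry of $(Y,Y')$, and then conditioning on $Y$,
\begin{align}
\|1-P\,Uh\|^2
&\le\E|1-P(Y)h(Y')|^2=\E|1-P(Y')h(Y)|^2\notag\\
&=\E\left[1-\frac{|UP|^2}{U(|P|^2)}\right]
=\E\left[\frac{U(p^2)-(Up)^2}{U(p^2)+y^2}\right].\label{eq:ratio}
\end{align}
The functions on the last line are evaluated at $Y$.

Let $F(x)$ be the vector of Hermite coefficients of the polynomial $z\mapsto p(\rho x+\sqrt{1-\rho^2}\,z)$. Then $F$ is a nonzero polynomial map of degree at most $d$. By Parseval's identity,
\[
|F|^2=U(p^2),\qquad |\nabla F|^2=\rho^2\,U(|\nabla p|^2).
\]
Apply the Gaussian Poincar\'e inequality, $\operatorname{Var}f(Z)\le\E|\nabla f(Z)|^2$, to this same polynomial in $z$. It gives
\[
U(p^2)-(Up)^2\le(1-\rho^2)\,U(|\nabla p|^2)=\theta^2|\nabla F|^2,
\qquad\text{where }\theta=\sqrt{e^{2t}-1}.
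\]
So the last ratio in \eqref{eq:ratio} is at most $\min(1,\theta^2|\nabla F|^2/|F|^2)\le\min(1,\theta|\nabla F|/|F|)$. Since $1/m\le\theta^2\le4t\le1$, Lemma~\ref{lem:grad} bounds its expectation by $O(d\sqrt t\,\log m)=O((d\log m)^{3/2}/\sqrt m)$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:rate}]
Let $\delta=m^{-d}$. For $y\ge\delta^2$, put $P=p-iy$ and take $q$ from Lemma~\ref{lem:inverse}. Consider the identity
\[
\frac1P=(2q-Pq^2)+\frac{(1-Pq)^2}{P}.
\]
Both $2q-Pq^2$ and $|1-Pq|^2$ are polynomials of degree at most $k$, and $|P|\ge y$ everywhere. Moment matching therefore gives
\begin{equation}\label{eq:res}
\left|\E\frac1{p(X)-iy}-\E\frac1{p(Y)-iy}\right|\le\frac{2\alpha}{y}.
\end{equation}
Define
\[
S(v)=\frac2\pi\int_{\delta^2}^{1/\delta}\frac{v}{v^2+y^2}\,dy,
\qquad
B(v)=\frac{\delta^2}{v^2+\delta^2}.
\]
Taking real parts in \eqref{eq:res} and integrating in $y$ gives
\[
|\E S(p(X))-\E S(p(Y))|\le4\alpha\,d\log m .
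\]
Taking imaginary parts at $y=\delta$ gives $\E B(p(X))\le\E B(p(Y))+2\alpha$.

For $v\ne0$, extending the integral in $S(v)$ to $(0,\infty)$ yields $\sgn v$. Hence
\[
|\sgn v-S(v)|\le\min(1,\delta^2/|v|)+\delta|v|\le2B(v)+\delta+\delta|v|,
\]
and the final bound also holds at $v=0$. We have $\E|p(X)|\le1$ and $\E|p(Y)|\le1$, because both second moments equal $1$. By anticoncentration,
\[
\E B(p(Y))\le\Pr\big(|p(Y)|\le\sqrt\delta\big)+\delta=O(d/\sqrt m).
\]
Altogether, $|\E\sgn p(X)-\E\sgn p(Y)|=O(\alpha\,d\log m+d/\sqrt m)$, which gives \eqref{eq:rate}.
\end{proof}

\section*{Sources of the ideas}

Obtaining low-degree approximations from the noise operator is standard; see for example \cite{KOS}. The integration in Step 3 is Duhamel's formula, and Step 4 is a form of Esseen's smoothing argument. Shifting the threshold so that anticoncentration is needed only for $Y$ is also done in \cite{Kane}.

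In Section~\ref{sec:poly}, Lemma~\ref{lem:grad} and its rotation argument are variants of ideas of Kane \cite{KanePRG}. Related local concentration estimates appear in \cite{OST,KM}. Approximating $1$ by polynomial multiples of $v-iy$ is the classical test for determinacy in the one-dimensional moment problem \cite{Akh}. We have not seen the residual arguments behind \eqref{eq:char} and \eqref{eq:res} applied to bounded independence before.

\end{document}
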